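\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[$\kappa$-solutions asymptotic to products of spheres]{On compact $\kappa$-solutions asymptotic to products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Haslhofer constructed a 1-parameter family of $\kappa$-solutions on $S^4$ with tangent flow $\R^2\times S^2$ at $-\infty$, and Bamler-Lai constructed such ovals for every cylinder $\R^k\times S^{n-k}$. We show that the spherical factor can be replaced by a product of up to $k+1$ spheres. For all $1\le l\le k+1$ and $p_1,\dots,p_l\ge2$ we construct a $\big(k-1+\binom l2\big)$-parameter family of $\kappa$-solutions on the sphere, with positive curvature operator, whose tangent flow at $-\infty$ is $\R^k\times S^{p_1}\times\dots\times S^{p_l}$. This gives new $\kappa$-solutions in every dimension $n\geq5$, and the number of parameters can grow quadratically in $n$. Every non-obtuse Euclidean simplex occurs as a rescaled backward limit of one of these solutions.
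\end{abstract}
\maketitle

\section{Introduction}

Singularities of Ricci flows with nonnegative curvature operator are modelled on the following class of ancient flows, which goes back to Perelman \cite{Per1}.

\begin{definition}[$\kappa$-solution]
An ancient Ricci flow is called a \emph{$\kappa$-solution} if its time-slices are complete and $\kappa$-noncollapsed at all scales, its curvature is bounded on compact time intervals, and $\Rm\ge0$ and $R>0$.
\end{definition}

In dimension 3 these flows are classified \cite{Bre20,BDS}, and the only compact simply connected examples are the round sphere and Perelman's oval \cite{Per2}. In dimension 4, Buttsworth \cite{But} found an $\mathrm{O}_2\times\mathrm{O}_3$-symmetric oval. Haslhofer \cite[Theorem 1.2]{Has} then constructed a 1-parameter family of $\Z_2^2\times\mathrm{O}_3$-symmetric $\kappa$-solutions on $S^4$ with tangent flow $\R^2\times S^2$ at $-\infty$, and conjectured a complete list in this dimension. For the steady case of his conjecture see \cite{Den,Fan}.

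As noted in \cite{DDSZ}, Haslhofer's construction extends to higher dimensions. The strongest existence result that we know of is due to Bamler-Lai \cite[Theorem 1.7]{BL2}. For each cylinder $\R^k\times S^{n-k}$ they realize all values of an asymptotic invariant, which gives a $(k-1)$-parameter family of ovals up to scaling. This matches the picture for mean curvature flow, where the corresponding ovals of Du-Haslhofer \cite{DH} are the only compact asymptotically cylindrical ancient flows \cite{BL1}.\\

The purpose of this paper is to show that Ricci flow has many more $\kappa$-solutions on spheres. Fix integers
\[
k\ge1,\qquad 1\le l\le k+1,\qquad p_1,\dots,p_l\ge2,
\]
and put $n=k+\sum p_i$, $m=k+1-l$ and $q_i=p_i-1$. The groups
\[
H=\mathrm{O}_{p_1+1}\times\dots\times\mathrm{O}_{p_l+1},\qquad G=\Z_2^m\times H
\]
act on $S^n\subset\R^m\times\R^{p_1+1}\times\dots\times\R^{p_l+1}$. We write $(y,z_1,\dots,z_l)$ for the coordinates, so that $\Z_2^m$ changes the signs of $y_1,\dots,y_m$.

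\begin{theorem}[new $\kappa$-solutions]\label{thm_main}
The sphere $S^n$ carries a $\big(k-1+\binom l2\big)$-parameter family of $G$-invariant $\kappa$-solutions with positive curvature operator, whose tangent flow at $-\infty$ is the shrinking soliton
\[
\R^k\times S^{p_1}\times\dots\times S^{p_l}.
\]
Here $\kappa$ depends only on $n$. Up to isometry, time translation and scaling, each solution occurs for only finitely many values of the parameters.
\end{theorem}

The case $k=2$, $l=1$, $p_1=2$ is Haslhofer's theorem, and for $l=1$ we only recover the known existence of ovals. To our knowledge all cases with $l\geq2$ are new. Taking $l=k+1$ and all $p_i=2$ gives $(n^2+5n-32)/18$ parameters in dimension $n=3k+2$, whereas the ovals have at most $n-3$.

The range of $l$ is optimal for this kind of symmetry. Indeed, where all $z_i\ne0$ an $H$-invariant metric is a multiply warped product
\begin{equation}\label{eq_warped}
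g=g_B+\sum_{i=1}^lf_i^2g_{S^{p_i}}
\end{equation}
over a $k$-dimensional base $B$. If a metric of the form \eqref{eq_warped} has positive sectional curvature, then the vectors $\nabla f_i$ have pairwise negative inner products, which forces $l\le k+1$.\\

The parameters are geometric invariants of the solutions. To describe them we need the following notion.

\begin{definition}[non-obtuse configuration]
A \emph{non-obtuse configuration} consists of vectors $a_1,\dots,a_l$ that span $\R^{l-1}$ and satisfy $a_i\cdot a_j\le0$ for $i\ne j$, as well as $\sum\theta_ia_i=0$ for some $\theta_i>0$ with $\sum\theta_i=1$. If $l\ge2$ we normalize by $\sum|a_i|^2=1$. If $l=1$, then $a_1=0$.
\end{definition}

For such a configuration, $\Delta_a=\{x\in\R^{l-1}:1+a_i\cdot x\ge0\text{ for all }i\}$ is a simplex with dihedral angles at most $\pi/2$. Up to similarity every simplex with this property arises in this way.

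We set $u_i=f_i^2/(2q_i)$, so that $u_i=|t|$ on the shrinking soliton. Along $\{y=0\}$ we denote by $e_\alpha$ a unit normal of $\{y_\alpha=0\}$. For a vector with nonnegative entries, $|\cdot|_1$ is the sum of the entries.

\begin{theorem}[prescribed invariants]\label{thm_inv}
For every non-obtuse configuration $a$ there are $S<\infty$ and $\eps_0\in(0,1)$ with the following property. For every $\zeta\in(0,\infty)^m$ with $|\zeta|_1<\eps_0$ there exist a $G$-invariant $\kappa(n)$-solution $(S^n,g(t))_{t\le-S}$ with positive curvature operator, and a point $o\in\{y=0\}$, such that:
\begin{enumerate}[(i)]
\item The parabolic blowdowns based at $o$ converge smoothly to the shrinking soliton $\R^k\times S^{p_1}\times\dots\times S^{p_l}$, and this is the tangent flow at $-\infty$.
\item $\langle\nabla u_i,\nabla u_j\rangle(o,t)\to a_i\cdot a_j$ as $t\to-\infty$.
\item At time $-S$ the function $\min_iu_i$ has maximum $S$, attained at $o$, and at this point $-\sum_if_i\nabla^2f_i(e_\alpha,e_\alpha)=\zeta_\alpha$ for $\alpha=1,\dots,m$.
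\item If $l=k+1$, then $(S^n,t^{-2}g(t))$ converges to $\Delta_a$ in the Gromov-Hausdorff sense as $t\to-\infty$.
\end{enumerate}
\end{theorem}

If $m=0$, there is no parameter $\zeta$. As in \cite{Has}, the solutions are subsequential limits, and we claim neither uniqueness nor continuous dependence on the parameters. The simplest new case is $k=1$, $l=2$.

\begin{corollary}[noncollapsed sausages]\label{cor_sausage}
For all $p_1,p_2\ge2$ there is a 1-parameter family of $\mathrm{O}_{p_1+1}\times\mathrm{O}_{p_2+1}$-invariant $\kappa$-solutions on $S^{p_1+p_2+1}$, with positive curvature operator, whose tangent flow at $-\infty$ is $\R\times S^{p_1}\times S^{p_2}$.
\end{corollary}

One should picture a tube with cross-section $S^{p_1}\times S^{p_2}$ and length proportional to $|t|$, in which the first sphere closes up at one end and the second sphere at the other. For $p_1=p_2=1$ there are collapsed solutions of this shape, due to Fateev \cite{Fat}. The functions $u_i$ are approximately linear along the tube. This is in contrast with the case of one spherical factor, where a $\kappa$-solution with dominant linear mode is a Bryant soliton times a Euclidean factor \cite[Theorem 1.4]{BL2}.

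We point out a conflict with a recent preprint. The third item of \cite[Theorem 1.4]{DDSZ} (Lemma 2.3 there) implies that a compact simply connected $\kappa$-solution with the symmetry and the tangent flow of Corollary \ref{cor_sausage} is the product of a Perelman oval and a round sphere. Our solutions are not products, so they are counterexamples to that statement. They do not contradict the sharp asymptotics of \cite{DDSZ}, which assume a tangent flow with a single spherical factor.\\

The proof has three main ingredients. The first is a choice of initial data. In place of the ellipsoids of \cite{Has} we use intersections of $l$ quadrics, of the type known from the theory of moment-angle manifolds \cite{BP}. The non-obtuseness of $a$ makes their curvature operator positive. The second ingredient is that the Hessians of the coordinate functions are dominated by the Ricci tensor, and remain so when these functions evolve by the heat equation. The use of $\Ric$ as a barrier for the Lichnerowicz equation is borrowed from Brendle \cite{Bre13}. The third is an explicit subsolution of the heat equation, which measures how far a spherical fiber is from splitting off. It propagates cylindricality backwards in time over arbitrarily many scales; compare \cite{BL2} for a propagation theorem with one sphere, proved by different methods.

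To prescribe $\zeta$ we use a degree argument in the spirit of \cite{HIMW,DH}. We also mention that polytopes occur as backward limits of collapsed mean curvature flows in work of Bourni-Langford-Tinaglia \cite{BLT}, and that steady solitons with $\mathrm{O}_p\times\mathrm{O}_q$-symmetry were constructed by Lavoyer-Peachey \cite{LP}.\\

Section \ref{sec2} contains estimates that hold for general $H$-invariant flows. Section \ref{sec3} introduces the approximating flows. Theorem \ref{thm_inv} (prescribed invariants) and Theorem \ref{thm_main} (new $\kappa$-solutions) are proved in Section \ref{sec4}.

\section{Estimates for multiply warped flows}\label{sec2}

Throughout this section $g(t)$ is an $H$-invariant Ricci flow on $S^n$ with $\Rm\ge0$, and $\Box=\partial_t-\Delta$.

A point is \emph{regular} if all $z_i\ne0$. The isotropy representation at such a point splits the tangent space into the horizontal space $TB$ and the tangent spaces $F_i$ of the spheres. Hence an invariant symmetric 2-tensor $h$ is block diagonal, with $h=h_ig$ on $F_i$. In particular \eqref{eq_warped} holds. The base $B$ is the regular part of the orbit space, and so is geodesically convex.

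Put $V_i=\nabla\log f_i$. The sectional curvatures of planes in $F_i$, of planes between $F_i$ and $F_j$, and of planes between $F_i$ and $TB$ are given respectively by
\[
L_i=\frac{1-|\nabla f_i|^2}{f_i^2},\qquad K_{ij}=-\langle V_i,V_j\rangle,\qquad A_i=-\frac{\nabla^2f_i|_{TB}}{f_i}.
\]
They are nonnegative, so $f_i$ is 1-Lipschitz and is concave on $B$. The Ricci curvature on $F_i$ is
\[
\eta_i=q_iL_i+N_i,\qquad\text{where}\quad N_i=\tr A_i+\sum_{j\ne i}p_jK_{ij}.
\]
From $\partial_t\log f_i=-\eta_i$ and $\Delta\log f_i=q_i|V_i|^2-N_i$ we get
\begin{equation}\label{eq_f}
\Box\log f_i=-\frac{q_i}{f_i^2},\qquad \Box u_i=-1-\frac{2}{q_i}|\nabla f_i|^2\in[-3,-1].
\end{equation}
The key quantities are
\[
\Phi_i=p_iL_i-\eta_i=L_i-N_i,\qquad \psi_i=f_i^2\Phi_i=1-|\nabla f_i|^2-f_i^2N_i\le1.
\]
They satisfy
\begin{equation}\label{eq_psi}
\begin{gathered}
|\partial_tu_i+1|=|2u_i\eta_i-1|\le1-\psi_i,\\
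|\nabla\psi_i|\le C(n)\big(f_i|\Rm|+f_i^2|\nabla\Rm|\big),
\end{gathered}
\end{equation}
where the second estimate holds because $F_i$ is parallel along horizontal curves.

The functions $f_i^2$, $h_i$, $L_i$, $\Phi_i$ and $\psi_i$ extend smoothly to all of $S^n$. To see this, note that $p_if_i^2h_i=\sum h(X,X)$, summed over the standard Killing fields of $\mathrm{O}_{p_i+1}$, and that a smooth invariant function vanishing on $\{z_i=0\}$ is divisible by $|z_i|^2$. Apply the latter to $f_i^2$, $f_i^2h_i$, $|\nabla f_i^2|^2$ and $1-|\nabla f_i|^2$.

\begin{proposition}[splitting function]\label{prop_psi}
Let $\Psi_i=\max(\psi_i,0)^3$.
\begin{enumerate}[(a)]
\item We have $\Box\Psi_i\le-6\Psi_i|V_i|^2$.
\item Let $h\ge0$ be an invariant solution of the Lichnerowicz heat equation $\partial_th=\Delta_Lh$, and let $c\ge0$ be a constant. If $h_i\ge c\,\Phi_i$ at some time, then this holds at all later times.
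\end{enumerate}
\end{proposition}

\begin{proof}
We compute at regular points and drop the index $i$ where possible. For $e,e'\in F_i$ and horizontal $X$, the horizontal part of $\nabla_{e'}e$ is $-\langle e,e'\rangle V$, and $\nabla_{e'}X=\langle V,X\rangle e'$. For a unit vector $e\in F_i$ this gives
\[
(\Delta h)(e,e)=\Delta h_i+2h(V,V)-2|V|^2h_i.
\]
Hence every invariant solution of $\partial_th=\Delta_Lh$ satisfies
\begin{equation}\label{eq_h}
\Box h_i=2(qL-|V|^2)h_i+2h(V,V)+2\langle A,h\rangle+2\sum_{j\ne i}p_jK_{ij}h_j.
\end{equation}
We apply this to $h=\Ric$, using $\Ric|_{TB}\ge pA$ and $\eta_j\ge pK_{ij}$. With $Q=|A|^2+\sum_{j\ne i}p_jK_{ij}^2$ we obtain
\begin{equation}\label{eq_eta}
\Box\eta\ge2(qL-|V|^2)\eta+2pA(V,V)+2pQ.
\end{equation}
Next, we have $\Box f=-(q+|\nabla f|^2)/f$ and $|\nabla^2f|^2=f^2Q+pf^2|V|^4$, as well as $\nabla|\nabla f|^2=-2f^2A(V)$. So the Bochner formula gives
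\[
\Box|\nabla f|^2=f^2\big(-2Q+4A(V,V)+2qL|V|^2\big).
\]
Combining this with $\Box f^{-2}=f^{-2}(2qf^{-2}-4|V|^2)$ we find
\begin{equation}\label{eq_L}
\Box L=2qL^2+2Q+4A(V,V)-4L|V|^2.
\end{equation}
In $\Phi=pL-\eta$ the terms involving $Q$ cancel. Since $A(V,V)\le N|V|^2$, we get from \eqref{eq_eta} and \eqref{eq_L} that
\begin{equation}\label{eq_Phi}
\Box\Phi\le2(qL-|V|^2)\Phi-2p|V|^2\Phi=\Big(\frac{2q}{f^2}-4p|V|^2\Big)\Phi.
\end{equation}

Where $\psi>0$, it follows from \eqref{eq_f}, \eqref{eq_Phi} and $p\ge2$ that
\[
\Box\log\psi\le-4p|V|^2+|\nabla\log\psi-2V|^2\le3|\nabla\log\psi|^2-2|V|^2.
\]
This is (a) at regular points. It extends to $S^n$ because $\Psi$ is $C^2$.

For (b), let $w=h_i-c\,\Phi$. On the open set $\{w<0\}$ we have $c\,\Phi>0$, so \eqref{eq_h} and \eqref{eq_Phi} give $\Box w\ge2(qL-|V|^2)w\ge2qLw$ at its regular points. By continuity $\Box w\ge2qLw$ on all of $\{w<0\}$. The maximum principle now yields (b).
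\end{proof}

For the rest of the section the flows are also assumed to be $\kappa$-noncollapsed at all scales, and constants may depend on $n$ and $\kappa$. The next lemma is a finite-time version of \cite[Theorem 11.7]{Per1}, with the same proof.

\begin{lemma}[local bounds]\label{lem_local}
Suppose that the flow is defined on $[-1,0]$ and that $R(o,0)\le D$. Then $\vol B_0(o,1)\ge c(D)>0$, and $|\nabla^j\Rm|\le C(D,j)$ on $B_0(o,D)\times[-\frac12,0]$.
\end{lemma}

\begin{proof}
By \cite[Corollary 11.6]{Per1} and Bishop-Gromov, a lower bound for $\vol B_0(o,1)$ bounds the curvature at time $0$ at bounded distance from $o$. Hamilton's Harnack inequality \cite{Ham93} and Shi's estimates then give the remaining bounds.

Suppose that the volume bound fails along a sequence. Choose $r_j\to0$ such that $B_0(o_j,r_j)$ has half the Euclidean volume, and rescale $r_j$ to $1$. By the previous paragraph there is a smooth complete limit, and it has $R(o,0)=0$. It is flat by the strong maximum principle, and hence equals $\R^n$ by noncollapsing. This contradicts the choice of $r_j$.
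\end{proof}

Suppose now that the flow is defined on $[\frac{17}{16}t_0,-S]$, where $t_0<-S<0$, and that
\begin{equation}\label{eq_typeI}
|t|R(o,t)\le n\qquad\text{for }t\in[t_0,-S].
\end{equation}
Let $\nu_t$ be the adjoint heat kernel measure based at $(o,-S)$. For $t\in[t_0,-S)$ and $r^2=|t|-S$ we have
\begin{equation}\label{eq_kernel}
d\nu_t\ge c(D)\,r^{-n}\,d\mathrm{vol}_{g(t)}\qquad\text{on }B_t(o,Dr).
\end{equation}
Indeed, consider the path that stays at $o$ for backward time $r^2/2$ and then follows a $g(t)$-geodesic. By Lemma \ref{lem_local} and $\Ric\ge0$, it shows that the reduced length is at most $C(D)$ on this ball. So \eqref{eq_kernel} follows from \cite[Corollary 9.5]{Per1}. Moreover, integrating Proposition \ref{prop_psi}(a) gives
\begin{equation}\label{eq_mono}
\int(1-\Psi_i)\,d\nu_t+6\int_t^{-S}\!\!\int\Psi_i|V_i|^2\,d\nu_s\,ds\le1-\Psi_i(o,-S).
\end{equation}

\begin{lemma}[backward propagation]\label{lem_back}
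In this situation, suppose that $u_i(o,-S)=S$ and $1-\psi_i(o,-S)\le\eps$, with $\eps>0$ sufficiently small. Then
\[
1-\psi_i(o,t)+\Big|\frac{u_i(o,t)}{|t|}-1\Big|\le C\eps^{1/(n+1)}\qquad\text{for all }t\in[t_0,-S].
\]
\end{lemma}

\begin{proof}
By \eqref{eq_f} we have $\int u_i\,d\nu_t\le3|t|$. By \eqref{eq_kernel} and Lemma \ref{lem_local} we have $\nu_t(B_t(o,sr))\ge cs^n$ for $0<s\le1$. Since $f_i$ is 1-Lipschitz, it follows that $f_i\le C|t|^{1/2}$ on $B_t(o,r)$. So \eqref{eq_psi} gives $|\nabla\Psi_i|\le C/r$ on this ball. Thus \eqref{eq_mono} implies
\[
1-\Psi_i(o,t)\le Cs+C\eps s^{-n}.
\]
Taking $s=\eps^{1/(n+1)}$ proves the bound for $\psi_i$. The bound for $u_i$ follows by integrating the first estimate in \eqref{eq_psi}.
\end{proof}

To control the curvature of the base we use a special case of Lai's curvature decay lemma \cite[Section 3]{Lai}. It states that there are $\tau_k>0$ and $C_k<\infty$ with the following property. If a complete $k$-dimensional Ricci flow on $[0,t]$, possibly of unbounded curvature, has $\Rm\ge0$, if $B_0(o,r)$ has at least half the Euclidean volume, and if $t\le\tau_kr^2$, then $R(o,t)\le C_k/t$.

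\begin{proposition}[cylindrical limits]\label{prop_cyl}
There is $\delta=\delta(n,\kappa)\in(0,1)$ with the following property. Consider a sequence of flows on $[-T_j,-1]$, where $T_j\to\infty$, with base points $o_j$ such that
\[
|t|R(o_j,t)\le\frac{n-k}2+\delta\qquad\text{on }[-T_j,-1].
\]
If $u_i(o_j,-1)\to1$ and $\psi_i(o_j,-1)\to1$ for every $i$, then the pointed flows converge smoothly to the shrinking soliton $\R^k\times S^{p_1}\times\dots\times S^{p_l}$ on $(-\infty,-1]$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_local} and the Harnack inequality, the curvature and its derivatives are uniformly bounded on bounded space-time neighborhoods of $(o_j,-1)$. On such neighborhoods $f_i$ is bounded and $\psi_i$ is uniformly Lipschitz in space and time. Hence \eqref{eq_kernel} and \eqref{eq_mono} show that $\psi_i\to1$ locally uniformly. Therefore $\nabla f_i\to0$, $u_i\to|t|$ and $A_i\to0$.

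In particular, bounded balls eventually consist of regular points. The horizontal leaves are totally geodesic, so they inherit the curvature bounds. They also inherit a lower volume bound, since the fibers have bounded size. So a subsequence converges to $\Sigma\times S^{p_1}\times\dots\times S^{p_l}$, where the spheres have $u_i=|t|$, and $\Sigma$ is a complete ancient $k$-dimensional Ricci flow with
\[
\Rm\ge0,\qquad |t|R_\Sigma(o,t)\le\delta\quad\text{for }t\le-1.
\]
If $\Sigma$ is flat, then it is static. The noncollapsing of the product at scale $|t|^{1/2}$ then shows that $\Sigma$ has Euclidean volume growth, so $\Sigma=\R^k$. It remains to prove that $\Sigma$ is flat if $\delta$ is small.

Let $D=\tau_k^{-1/2}$. We claim that for small $\delta$ the ball $B_t(o,D|t|^{1/2})\subset\Sigma$ has at least half the Euclidean volume, for every such limit $\Sigma$ and every $t\le-1$. If not, take counterexamples with $\delta\to0$ and rescale the offending time to $-1$. The local bounds and the noncollapsing of the products persist. So we obtain a limit with $R_\Sigma(o,\cdot)=0$. It is flat, hence equal to $\R^k$ by the argument just given, which is a contradiction.

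The curvature decay lemma on $[t,-1]$ now gives $R_\Sigma(o,-1)\le C_k/(|t|-1)$. Letting $t\to-\infty$ and using the strong maximum principle, we conclude that $\Sigma$ is flat.
\end{proof}

\section{Flows starting from intersections of quadrics}\label{sec3}

We now set up the approximating flows. Fix a non-obtuse configuration $a$. From here on, constants may depend on $n$ and $a$ unless stated otherwise.

For $T\ge1$ and $b\in(0,\infty)^m$ with $|b|_1\le\frac12$, consider the functions
\[
\varphi_i(x,y,z)=\tfrac12|z_i|^2+\tfrac12\delta_{i1}\sum_\alpha b_\alpha y_\alpha^2-q_i(T+a_i\cdot x)
\]
on $\R^{l-1}\times\R^m\times\prod\R^{p_i+1}$, and put
\[
M_{T,b}=\{\varphi_1=\dots=\varphi_l=0\}.
\]
Up to scaling, $\sum\theta_ia_i=0$ is the only linear relation among the $a_i$. Hence $M_{T,b}$ is a smooth graph over the ellipsoid
\begin{equation}\label{eq_ellipsoid}
\sum_i\frac{\theta_i}{2q_i}|z_i|^2+\frac{\theta_1}{2q_1}\sum_\alpha b_\alpha y_\alpha^2=T.
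\end{equation}
Radial projection identifies it $G$-equivariantly with $S^n$. Let $g_{T,b}(t)$ be the maximal Ricci flow that starts at $t=0$ from the induced metric.

\begin{proposition}[positivity and noncollapsing]\label{prop_initial}
The flow $g_{T,b}(t)$ has positive curvature operator and is $\kappa$-noncollapsed at all scales, where $\kappa>0$ depends only on $n$.
\end{proposition}

\begin{proof}
The Gram matrix of the Euclidean gradients $D\varphi_i$ is
\[
\Gamma_{ij}=q_iq_j\,a_i\cdot a_j+\delta_{ij}\Big(|z_i|^2+\delta_{i1}\sum_\alpha b_\alpha^2y_\alpha^2\Big).
\]
A null vector would be a multiple of $(\theta_i/q_i)$ and would force $y=0$ and $z=0$, contrary to \eqref{eq_ellipsoid}. So $\Gamma$ is positive definite. Its off-diagonal entries are nonpositive. It is irreducible, since a splitting of the $a_i$ into two mutually orthogonal groups would give two independent relations. Writing $\Gamma=s(\mathrm{Id}-P)$ with $s$ large and summing the Neumann series, we see that all entries $\Gamma^{ij}$ of the inverse are positive.

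Let $E_j=D^2\varphi_j|_{TM}\ge0$. The second fundamental form of $M_{T,b}$ is $-\sum\Gamma^{ij}E_j\,D\varphi_i$. So the Gauss equation reads
\[
\Rm(X,Y,Z,W)=\sum_{i,j}\Gamma^{ij}\big(E_i(X,Z)E_j(Y,W)-E_i(X,W)E_j(Y,Z)\big).
\]
The Kulkarni-Nomizu product of two nonnegative forms is a nonnegative curvature operator. Moreover $\sum E_j$ is positive definite, because a tangent vector with $dy=dz=0$ satisfies $a_i\cdot dx=0$ for all $i$. Hence $\Rm>0$, and this is preserved by the flow \cite{Ham86}.

For $e\in F_i$ we have $E_j(e,\cdot)=\delta_{ij}\langle e,\cdot\rangle$. Also, for any tangent vector there are $q_i$ orthonormal vectors in $F_i$ orthogonal to it. Therefore at $t=0$,
\begin{equation}\label{eq_initial}
L_i=\Gamma^{ii},\qquad\Ric\ge\sum_{i,j}q_i\Gamma^{ij}E_j,\qquad R\ge\sum_{i,j}q_iq_j\Gamma^{ij}.
\end{equation}

In particular, the differential of $\varphi=(\varphi_1,\dots,\varphi_l)$ at a point $w\in M_{T,b}$ has a right inverse of norm at most $R(w)^{1/2}$. Since $|D^2\varphi|\le C(n)$, the implicit function theorem shows that $M_{T,b}$ contains a 1-Lipschitz graph over a ball of radius $c(n)R(w)^{-1/2}$ in $T_wM_{T,b}$. Thus
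\begin{equation}\label{eq_vol}
\vol B(w,\sqrt\tau)\ge c(n)\,\tau^{n/2}\big(1+\tau R(w)\big)^{-n/2}\qquad\text{for all }\tau>0.
\end{equation}
Let $P_\tau$ be the heat semigroup of the initial metric, and let $\int\chi^2=1$. Since $\Ric\ge0$, integrating the local logarithmic Sobolev inequality \cite[Theorem 5.5.2]{BGL} gives
\[
\int\chi^2\log\chi^2\le4\tau\int|\nabla\chi|^2+\int P_\tau(\chi^2)\log P_\tau(\chi^2).
\]
By \cite{LY}, the heat kernel with pole $w$ is at most $C(n)/\vol B(w,\sqrt\tau)$. So by Jensen's inequality and \eqref{eq_vol}, the last integral is at most
\[
C(n)-\frac n2\log\tau+\frac n2\int\chi^2\log(1+\tau R)\le C'(n)-\frac n2\log\tau+\tau\int R\chi^2.
\]
Hence Perelman's entropy satisfies $\mu(g_{T,b}(0),\tau)\ge-C(n)$ for all $\tau>0$. The noncollapsing follows from \cite[Sections 3 and 4]{Per1}.
\end{proof}

For $\xi=(\xi',\xi'')\in\R^{l-1}\times\R^m=\R^k$, let $v_\xi$ be the solution of $\Box v_\xi=0$ with initial value $\xi\cdot(x,y)$. It is $H$-invariant and depends linearly on $\xi$. Put
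\[
\Lambda_\xi=|\xi'|+\Big(\frac{2T}{\theta_1}\sum_\alpha b_\alpha(\xi''_\alpha)^2\Big)^{1/2}.
\]
By \eqref{eq_ellipsoid} and $|a_i|\le1$, we have $|\xi\cdot D\varphi_i|\le q_i\Lambda_\xi$ on $M_{T,b}$.

\begin{proposition}[preserved inequalities]\label{prop_pres}
At all times we have
\begin{gather}
-\Lambda_\xi\Ric\le\nabla^2v_\xi\le\Lambda_\xi\Ric,\label{eq_hess}\\
|\xi|^2-\Lambda_\xi^2R\le|\nabla v_\xi|^2\le|\xi|^2,\label{eq_grad}\\
\big|\langle\nabla v_\xi,\nabla u_i\rangle-a_i\cdot\xi\big|\le3|\xi|(1-\psi_i)\qquad\text{if }\xi\in\R^{l-1},\label{eq_slope}\\
\psi_1\le1-|b|_1.\label{eq_b}
\end{gather}
At times $t\ge T/16$ we also have
\begin{equation}\label{eq_flat}
|\langle\nabla v_\xi,V_i\rangle|\le\Lambda_\xi R,\qquad|\Rm(\cdot,\cdot)\nabla v_\xi|\le C\Lambda_\xi R^{3/2}.
\end{equation}
\end{proposition}

\begin{proof}
At $t=0$ we have
\[
\nabla^2v_\xi=-\sum\Gamma^{ij}(\xi\cdot D\varphi_i)E_j,\qquad|\xi|^2-|\nabla v_\xi|^2=\sum\Gamma^{ij}(\xi\cdot D\varphi_i)(\xi\cdot D\varphi_j).
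\]
So \eqref{eq_hess} and \eqref{eq_grad} hold initially, by \eqref{eq_initial}. Both $\Ric$ and $\nabla^2v_\xi$ solve the Lichnerowicz heat equation. Since the sectional curvature is nonnegative, this equation preserves nonnegativity by Hamilton's tensor maximum principle. This proves \eqref{eq_hess}.

Taking the inner product of the two nonnegative tensors $\Lambda_\xi\Ric\pm\nabla^2v_\xi$ gives $|\nabla^2v_\xi|^2\le\Lambda_\xi^2|\Ric|^2$. Hence
\[
\Box|\nabla v_\xi|^2=-2|\nabla^2v_\xi|^2\le0,\qquad\Box\big(|\nabla v_\xi|^2+\Lambda_\xi^2R\big)\ge0,
\]
and \eqref{eq_grad} follows.

Next, let $\xi\in\R^{l-1}$ be a unit vector and put $h=\Ric+\nabla^2v_\xi\ge0$. At $t=0$,
\[
h_i\ge\sum_jq_j(1+a_j\cdot\xi)\Gamma^{ji}\ge q_i(1+a_i\cdot\xi)L_i\ge q_i(1+a_i\cdot\xi)\Phi_i.
\]
By Proposition \ref{prop_psi} (splitting function), the inequality between the outer terms persists. We have $h_i=\eta_i+\langle\nabla v_\xi,V_i\rangle$, so multiplying by $2u_i$ gives
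\[
2u_i\eta_i+\langle\nabla v_\xi,\nabla u_i\rangle\ge(1+a_i\cdot\xi)\psi_i.
\]
Together with \eqref{eq_psi} this yields $\langle\nabla v_\xi,\nabla u_i\rangle-a_i\cdot\xi\ge-3(1-\psi_i)$. The same inequality for $-\xi$ completes the proof of \eqref{eq_slope}.

By Proposition \ref{prop_psi}(a) it suffices to check \eqref{eq_b} at $t=0$. Put $s=|\nabla f_1|^2=1-\Gamma^{11}|z_1|^2$ and $d=|z_1|^2+\sum b_\alpha^2y_\alpha^2$. As quadratic forms $\Gamma\ge\mathrm{diag}(d,0,\dots,0)$, and so $\Gamma^{11}d\le1$. Hence $|\nabla y_\alpha|^2=1-\Gamma^{11}b_\alpha^2y_\alpha^2\ge1-s$. By the Gauss equation $N_1\ge\Gamma^{11}\sum b_\alpha|\nabla y_\alpha|^2$. Using $|b|_1\le\frac12$, we conclude that
\[
1-\psi_1\ge s+(1-s)^2|b|_1\ge|b|_1.
\]

Finally, the first estimate in \eqref{eq_flat} is the $F_i$-component of \eqref{eq_hess}. For the second, note that $R\ge1/\Gamma_{11}\ge c/T$ initially, and hence $R\ge c/T$ at all times. So at a point with $t\ge T/16$ and scalar curvature $R$, Lemma \ref{lem_local} (local bounds) controls the flow on a backward parabolic ball of radius $cR^{-1/2}$. On this ball $|\nabla^2v_\xi|\le C\Lambda_\xi R$. Interior estimates for the Lichnerowicz heat equation give $|\nabla^3v_\xi|\le C\Lambda_\xi R^{3/2}$ at its center. The Ricci identity completes the proof.
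\end{proof}

We record a consequence. Choose $\Lambda=C(1+T|b|_1)^{1/2}$ such that $\Lambda_\xi\le\Lambda|\xi|$ for all $\xi$. Consider a regular point with $t\ge T/16$ and $\Lambda^2R\le\frac12$. By \eqref{eq_grad}, the map $\xi\mapsto\nabla v_\xi$ is an isomorphism from $\R^k$ onto the horizontal space, with inverse of norm at most $\sqrt2$. So by \eqref{eq_flat} we have $|V_i|\le C\Lambda R$, and every curvature component with a horizontal entry is $O(\Lambda R^{3/2})$. In particular,
\begin{equation}\label{eq_R}
\eta_i=\frac1{2u_i}+O(\Lambda R^{3/2}),\qquad R=\sum_i\frac{p_i}{2u_i}+O(\Lambda R^{3/2}).
\end{equation}

The next lemma provides a base point and a final time.

\begin{lemma}[center]\label{lem_center}
At each time, $\min_iu_i$ attains its maximum $\rho(t)$ on a unique $H$-orbit, which we call the center. It lies in $\{y=0\}$, and on it $u_1=\dots=u_l$. If $0<S\le T/2$, then $\rho(\sigma)=S$ for a unique time $\sigma$, and
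\[
T/8\le\sigma\le T-S.
\]
The time $\sigma$ and the center at that time depend continuously on $b$.
\end{lemma}

\begin{proof}
Since the curvature is positive, $\min_i\sqrt{u_i}$ is strictly concave on $B$. So the maximizing orbit is unique. It is therefore $\Z_2^m$-invariant, and so lies in $\{y=0\}$. Suppose that $u_j>\rho$ there. Since $K_{ij}>0$, moving in the direction $-\nabla u_j$ increases every $u_i$ with $i\ne j$, which contradicts maximality.

The function $\rho$ is continuous and strictly decreasing, and $\rho(0)=T$. It tends to $0$, because the flow shrinks to a round point \cite{BW}. This gives the existence and uniqueness of $\sigma$. The continuity in $b$ follows from the two uniqueness statements and the continuous dependence of the Ricci flow on its initial data.

By \eqref{eq_f} and \eqref{eq_ellipsoid} we have $\sum\theta_iu_i\le T-t$, so $\sigma\le T-S$. Let $v_\alpha$ be the solution of the heat equation with initial value $y_\alpha$, and put
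\[
W=\sum_i\theta_iu_i+\frac{\theta_1}{2q_1}\sum_\alpha b_\alpha v_\alpha^2.
\]
Then $W=T$ initially, and $\Box W\ge-4$ by \eqref{eq_f} and \eqref{eq_grad}. Each $v_\alpha$ is odd in $y_\alpha$, so it vanishes at the center. Hence $S\ge T-4\sigma$.
\end{proof}

\section{Construction of the ancient solutions}\label{sec4}

We first prove Theorem \ref{thm_inv} (prescribed invariants), and then deduce Theorem \ref{thm_main} (new $\kappa$-solutions) from it.

\begin{proof}[Proof of Theorem \ref{thm_inv}]
Let $\kappa$ and $\delta$ be the constants from Proposition \ref{prop_initial} and Proposition \ref{prop_cyl}. Let $S$ be large and let $T\ge32nS$. We translate time in $g_{T,b}$ so that the time $\sigma$ from Lemma \ref{lem_center} (center) becomes $-S$, and we choose a point $o$ in the center at that time. Put
\[
t_0=-S-\sigma/2,\qquad I=[t_0,-S].
\]
Then $T/16\le|t_0|\le T$, and at time $t_0$ the flow has existed for a time at least $T/16$. In particular, \eqref{eq_flat} and \eqref{eq_R} are available on $I$. Define
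\begin{align*}
\mathcal E(b)&=\max_{t\in I}|t|R(o,t)-\frac{n-k}2,\\
\beta_\alpha(b)&=\sum_if_i^2A_i(e_\alpha,e_\alpha)\Big|_{(o,-S)}.
\end{align*}
These are continuous functions of $b$. Note that $\mathcal E(b)\le\delta$ implies \eqref{eq_typeI}.

At a regular point of $\{y=0\}$, the horizontal space is the orthogonal sum of the lines $\R e_\alpha$ and the $(l-1)$-dimensional subspace $\mathcal H$ fixed by $\Z_2^m$. The space $\mathcal H$ contains all $V_i$, and it contains $\nabla v_\xi$ for $\xi\in\R^{l-1}$. If $R\le\frac12$ at the point, then by \eqref{eq_grad} the map $\xi\mapsto\nabla v_\xi$ is an isomorphism $\R^{l-1}\to\mathcal H$ with inverse of norm at most $\sqrt2$. So \eqref{eq_flat} gives $|V_i|\le CR$ and $|A_i|_{\mathcal H}|\le CR^{3/2}$. For large $S$ we conclude that
\begin{equation}\label{eq_final}
\mathcal E(b)\le\delta\quad\Longrightarrow\quad1-\psi_i(o,-S)\le|\beta(b)|_1+CS^{-1/2}.
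\end{equation}

\begin{claim}[small bending]\label{claim_small}
If $S$ is sufficiently large and $|b|_1\le1/T$, then $\mathcal E(b)<\delta$. Moreover, $R\le n/\min_iu_i$ on the set $Z=\{\min_iu_i\ge S\}\subset S^n\times I$.
\end{claim}

\begin{proof}
Here $\Lambda\le C$. So by \eqref{eq_R} there is $c_0>0$ such that
\begin{equation}\label{eq_compare}
\frac R2\le\sum_i\frac{p_i}{2u_i}\le2R
\end{equation}
at all regular points of $S^n\times I$ with $R\le c_0$. Take $S>n/c_0$. Then on $Z$ the inequality $R\le c_0$ implies $R\le n/\min_iu_i<c_0$.

The set $Z$ is connected, since its time-slices are convex in $B$ and the $u_i$ increase backwards in time. The flow continues for a time $\sigma/2$ after $t_0$, so the maximum principle gives $\min R(\cdot,t_0)\le n/\sigma$. Hence some regular point at time $t_0$ has $R\le16n/T\le1/(2S)$. By \eqref{eq_compare} this point lies in $Z$. By connectedness $R<c_0$ on all of $Z$, which proves the second assertion.

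We have $\{o\}\times I\subset Z$. As long as all $u_i(o,t)$ lie in $[|t|/2,2|t|]$, we get from \eqref{eq_R} that
\[
-\partial_tu_i(o,t)=2u_i\eta_i=1+O(S^{-1/2}).
\]
Starting from $u_i(o,-S)=S$, a continuity argument gives $u_i(o,t)=(1+O(S^{-1/2}))|t|$ on $I$. Using \eqref{eq_R} once more, we obtain $\mathcal E(b)=O(S^{-1/2})$.
\end{proof}

The next two claims are needed only if $m\ge1$.

\begin{claim}[no return]\label{claim_return}
There is $\eps_0\in(0,1)$ such that the following holds for all sufficiently large $S$ and all $T\ge32nS$. If $\mathcal E(b)\le\delta$ and $|\beta(b)|_1\le\eps_0$, then $\mathcal E(b)<\delta$ and $|b|_1<\frac12$.
\end{claim}

\begin{proof}
Otherwise there is a sequence of counterexamples $(S_j,T_j,b_j)$ with $S_j\to\infty$ and $\beta(b_j)\to0$. By \eqref{eq_final} we have $\psi_i(o_j,-S_j)\to1$, so $b_j\to0$ by \eqref{eq_b}. Hence for large $j$ there are times $t_j\in I$ with
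\begin{equation}\label{eq_bad}
|t_j|R(o_j,t_j)=\frac{n-k}2+\delta.
\end{equation}
By Lemma \ref{lem_back} (backward propagation) we have $\psi_i(o_j,t_j)\to1$ and $u_i(o_j,t_j)/|t_j|\to1$.

After passing to a subsequence there are two cases. If $|t_j|/T_j\to0$, we rescale $t_j$ to $-1$ and apply Proposition \ref{prop_cyl} (cylindrical limits). If instead $|t_j|/T_j$ is bounded below, then
\[
\Lambda^2R(o_j,t_j)\le C(1+T_j|b_j|_1)/|t_j|\to0,
\]
and we apply \eqref{eq_R}. In both cases $|t_j|R(o_j,t_j)\to\frac{n-k}2$, which contradicts \eqref{eq_bad}.
\end{proof}

We now fix $S$ large and $\eps_0$ small, depending only on $n$ and $a$, and we fix $\zeta$ as in the theorem.

\begin{claim}[prescribed bending]\label{claim_degree}
For every $T\ge32nS$ there is $b$ with $\mathcal E(b)<\delta$ and $\beta(b)=\zeta$.
\end{claim}

\begin{proof}
By symmetry, $\nabla v_\alpha$ is a multiple of $e_\alpha$ at $o$. So if $\mathcal E(b)\le\delta$ and $Tb_\alpha$ is small, then \eqref{eq_grad} and \eqref{eq_flat} give $\beta_\alpha(b)\le C(Tb_\alpha)^{1/2}$. We can therefore choose $b_*>0$ such that, for each $\alpha$, we have $Tb_*<\zeta_\alpha$, and $\beta_\alpha(b)<\zeta_\alpha$ whenever $b_\alpha=b_*$ and $\mathcal E(b)\le\delta$. Consider the bounded open set
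\[
\Omega=\big\{b\in\R^m:\ b_\alpha>b_*\text{ for all }\alpha,\ \ |b|_1<\tfrac12,\ \ \mathcal E(b)<\delta\big\}.
\]
It contains $\zeta/T$ by Claim \ref{claim_small} (small bending).

Let $b\in\partial\Omega$. If $b_\alpha=b_*$ for some $\alpha$, then both $\beta_\alpha(b)$ and $Tb_\alpha$ are less than $\zeta_\alpha$. Otherwise $|b|_1=\frac12$ or $\mathcal E(b)=\delta$. In that case $|\beta(b)|_1>\eps_0>|\zeta|_1$ by Claim \ref{claim_return} (no return), and $|Tb|_1>1>|\zeta|_1$ by Claim \ref{claim_small}. So the linear homotopy from $\beta$ to the map $b\mapsto Tb$ avoids $\zeta$ on $\partial\Omega$. Hence $\deg(\beta,\Omega,\zeta)=1$, and the claim follows.
\end{proof}

Choose $T_j\to\infty$ and let $g_j(t)$ be the flows given by Claim \ref{claim_degree}, or by Claim \ref{claim_small} if $m=0$. By Lemma \ref{lem_local}, their geometry is uniformly controlled at bounded distance from $(o_j,-S)$.

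\begin{claim}[diameter bound]\label{claim_diam}
The diameters of the metrics $g_j(-S)$ are bounded.
\end{claim}

\begin{proof}
Suppose not. Then along a subsequence there are unit speed geodesics $\gamma_j$ in $B$, starting at the center, whose lengths tend to infinity. We may assume that $f_i\circ\gamma_j\to\phi_i$, locally uniformly on $[0,\infty)$ and in $C^2$ near $0$. Each $\phi_i$ is concave and nonnegative, and hence nondecreasing.

Write $\gamma_j'(0)=\nabla v_{\xi_j}+\sum_\alpha w_{j,\alpha}e_\alpha$ with $\xi_j\in\R^{l-1}$. The $a_i$ positively span $\R^{l-1}$, so there is $c>0$ with $\min_ia_i\cdot\xi\le-2c|\xi|$ for all $\xi$. By \eqref{eq_slope}, \eqref{eq_final} and our choice of $S$ and $\eps_0$, we get
\[
\min_i\,(u_i\circ\gamma_j)'(0)\le-c|\xi_j|.
\]
Since all $\phi_i'(0)\ge0$, this forces $\xi_j\to0$. If $m=0$, this is already a contradiction. In general it gives $\phi_i'(0)=0$, so every $\phi_i$ is constant. On the other hand, $A_i(e_\alpha,e_{\alpha'})=0$ for $\alpha\ne\alpha'$ by symmetry. Hence
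\[
-\sum_i\phi_i(0)\phi_i''(0)=\lim_{j\to\infty}\sum_\alpha\zeta_\alpha w_{j,\alpha}^2\ge\min_\alpha\zeta_\alpha>0,
\]
which is a contradiction.
\end{proof}

By Claim \ref{claim_diam} (diameter bound), the Harnack inequality and Hamilton's compactness theorem \cite{Ham95}, a subsequence converges to a compact $\kappa$-solution $g(t)$, $t\le-S$. The isometric $G$-actions converge as well, and nearby actions are conjugate \cite{GK}. So after applying equivariant diffeomorphisms we may assume that $g_j(t)\to g(t)$ smoothly on $S^n$ and that $o_j\to o$. Property (iii) holds by construction.

The sphere $S^n$ is not a product, it carries no K\"ahler metric, and its only symmetric metrics are round. So Hamilton's strong maximum principle and the holonomy classification give $\Rm>0$; see \cite[Theorem 7.34]{CLN} and its proof.

For $\xi\in\R^{l-1}$ we have $|\nabla v_\xi|\le|\xi|$ and $|\partial_tv_\xi|\le|\xi|R$. So after subtracting constants these functions also subconverge smoothly. For such $\xi$, the estimates \eqref{eq_hess}, \eqref{eq_grad}, \eqref{eq_slope} and \eqref{eq_flat} hold on the limit with $\Lambda_\xi=|\xi|$. Furthermore,
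\[
|t|R(o,t)\le\frac{n-k}2+\delta\qquad\text{for all }t\le-S.
\]

We now prove (i). By \eqref{eq_final}, Lemma \ref{lem_back} and our choice of $S$ and $\eps_0$, we have $\psi_i(o,t)\ge\frac34$ and $|t|/2\le u_i(o,t)\le2|t|$. By \eqref{eq_psi} there is $c>0$ such that on $B_t(o,c|t|^{1/2})$ we have $\psi_i\ge\frac12$, and $f_i$ is comparable to $|t|^{1/2}$. So \eqref{eq_kernel} and \eqref{eq_mono} give
\[
\int_{-\infty}^{-2S}|t|^{-\frac n2-1}\int_{B_t(o,c|t|^{1/2})}|\nabla f_i|^2\,d\mathrm{vol}_{g(t)}\,dt<\infty.
\]
Consider any sequence of parabolic blowdowns based at $o$. By Lemma \ref{lem_local} and \eqref{eq_f}, the rescaled functions $f_i$ subconverge smoothly in a backward neighborhood of $(o,-1)$. The integral above is scale invariant and its tails tend to zero, so the limits have vanishing gradient. Since $1-\psi_i=|\nabla f_i|^2-f_i\tr_{F_i^\perp}\nabla^2f_i$, we conclude that
\[
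\psi_i(o,t)\to1\qquad\text{as }t\to-\infty.
\]
By \eqref{eq_psi} this implies $u_i(o,t)/|t|\to1$. Proposition \ref{prop_cyl} (cylindrical limits) now gives the convergence in (i). The reduced length of $(o,t)$ is bounded, so the limit is Perelman's asymptotic soliton, which agrees with the tangent flow at $-\infty$ by \cite{CMZ}.

For (ii), let $o'$ be any regular point of $\{y=0\}$ at which $R\to0$ and all $\psi_i\to1$ as $t\to-\infty$. By \eqref{eq_grad}, the map $\xi\mapsto\nabla v_\xi(o',t)$ is asymptotically an isometry from $\R^{l-1}$ onto $\mathcal H$. Since $\nabla u_i\in\mathcal H$, the estimate \eqref{eq_slope} yields
\begin{equation}\label{eq_gram}
\lim_{t\to-\infty}\langle\nabla u_i,\nabla u_j\rangle(o',t)=a_i\cdot a_j.
\end{equation}
In particular this holds for $o'=o$.

It remains to prove (iv), so let $m=0$. Define $X_t:S^n\to\R^k$ by $\xi\cdot X_t=v_\xi(\cdot,t)-v_\xi(o,t)$. Fix a small $\eps>0$ and consider the convex set
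\[
B^\eps_t=\{\min_iu_i\ge\eps|t|\}\subset B.
\]
In the following estimates $t\to-\infty$, and the constants may depend on $\eps$. By Claim \ref{claim_small} we have $R=O(|t|^{-1})$ on $B^\eps_t$. So by \eqref{eq_flat} we have $|V_i|=O(|t|^{-1})$ there, and the horizontal Ricci curvature is $O(|t|^{-3/2})$. At points of $B_t^\eps$ within distance $O(|t|)$ of $o$, it follows that $u_i=O(|t|)$ and $\psi_i=1-o(1)$. Along any unit speed geodesic in this region, \eqref{eq_hess}, \eqref{eq_grad} and \eqref{eq_slope} give
\[
X_t''=O(|t|^{-3/2}),\qquad|X_t'|=1+o(1),\qquad u_i'=a_i\cdot X_t'+o(1).
\]
So with respect to the metric $t^{-2}g(t)$, the map $X_t/|t|$ distorts distances by $o(1)$ on bounded parts of $B^\eps_t$, and there
\[
u_i/|t|=1+a_i\cdot X_t/|t|+o(1).
\]
A geodesic from $o$ in any direction can be continued until it leaves $B^\eps_t$. Since $\Delta_a$ is bounded, it follows that the rescaled sets $B_t^\eps$ converge to $\{x:1+a_i\cdot x\ge\eps\text{ for all }i\}$.

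Finally, let $\gamma:[0,d]\to B$ be any unit speed geodesic from $o$. By concavity $f_i(\gamma(s))\ge(1-s/d)f_i(o)$, so $\gamma(s)\in B_t^\eps$ for $s\le(1-2\sqrt\eps)d$. Hence for very negative $t$ we have $d\le C|t|$, and $B_t^\eps$ is $C\sqrt\eps|t|$-dense in $B$, with $C$ independent of $\eps$. Concavity also gives $f_i\le f_i(o)+|\nabla f_i(o)|\,d\le C|t|^{1/2}$, so the orbits have diameter $o(|t|)$. Letting $\eps\to0$ proves (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We extend the solutions from Theorem \ref{thm_inv} (prescribed invariants) up to their extinction times. As in Lemma \ref{lem_center}, they have a unique center at each time, and $\rho(t)$ is strictly decreasing. We first compare them up to time translation, scaling and $G$-equivariant isometry.

Suppose that $l\ge2$. Consider the symmetric $l\times l$ matrices with negative off-diagonal entries, lowest eigenvalue $0$, and trace $1$. By the Perron-Frobenius theorem the kernel of such a matrix is spanned by a positive vector. So these matrices are Gram matrices of non-obtuse configurations, and they form a manifold of dimension $\binom{l+1}2-2$. For each of them fix one configuration $a$ and one choice of $S$ and $\eps_0$. Together with $\zeta/\eps_0$, which ranges over an open $m$-simplex, we have
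\[
\binom{l+1}2-2+m=k-1+\binom l2
\]
parameters.

Suppose that two of the resulting solutions agree after lengths are scaled by a factor $\lambda$. The base point of the second is then a point $o'$ of the first to which \eqref{eq_gram} applies. So the two Gram matrices differ by the factor $\lambda^2$. Both have trace $1$, so $\lambda=1$ and they are equal. Hence the values of $S$ agree, and by (iii) so do the values of $\zeta$.

Suppose now that $l=1$, so that $m=k$. As parameter space we take the open $(k-1)$-simplex $\{|\zeta|_1=\eps_0/2\}$. The center is the orbit $\{y=0\}$ at all times, and $\nabla f_1=0$ on it. Consider the scale invariant function
\[
t\mapsto f_1^2\tr A_1(o,t)=-q_1\big(\partial_tu_1(o,t)+1\big).
\]
It is real-analytic by \cite{Kot}. It tends to $0$ as $t\to-\infty$ by (i), and to $k$ at the extinction time by \cite{BW}. So it equals $\eps_0/2$ at only finitely many times. By (iii), a given solution therefore occurs for only finitely many $\zeta$.

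Finally, we allow arbitrary isometries. The isometry group of a given solution is a compact Lie group. The group $G$ is compact with semisimple identity component, so it has only finitely many conjugacy classes of homomorphisms into any compact Lie group. Thus each solution carries only finitely many inequivalent isometric $G$-actions. By the above, each of these accounts for finitely many parameters, and the theorem follows.
\end{proof}

\begin{thebibliography}{DDSZ}

\bibitem[BGL]{BGL} D. Bakry, I. Gentil, M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem[BL1]{BL1} R. Bamler, Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

\bibitem[BL2]{BL2} R. Bamler, Y. Lai, \emph{Cylindrical Ricci flows and the PDE-ODI principle}, arXiv:2611.29246.

\bibitem[BW]{BW} C. B\"ohm, B. Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008).

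\bibitem[BLT]{BLT} T. Bourni, M. Langford, G. Tinaglia, \emph{Ancient mean curvature flows out of polytopes}, Geom. Topol. 26 (2022).

\bibitem[Bre13]{Bre13} S. Brendle, \emph{Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math. 194 (2013).

\bibitem[Bre20]{Bre20} S. Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. 225 (2020).

\bibitem[BDS]{BDS} S. Brendle, P. Daskalopoulos, N. Sesum, \emph{Uniqueness of compact ancient solutions to three-dimensional Ricci flow}, Invent. Math. 226 (2021).

\bibitem[BP]{BP} V. Buchstaber, T. Panov, \emph{Toric topology}, Amer. Math. Soc., 2015.

\bibitem[But]{But} T. Buttsworth, \emph{$SO(2)\times SO(3)$-invariant Ricci solitons and ancient flows on $\mathbb S^4$}, arXiv:2104.12996.

\bibitem[CMZ]{CMZ} P.-Y. Chan, Z. Ma, Y. Zhang, \emph{Ancient Ricci flows with asymptotic solitons}, arXiv:2106.06904.

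\bibitem[CLN]{CLN} B. Chow, P. Lu, L. Ni, \emph{Hamilton's Ricci flow}, Amer. Math. Soc., 2006.

\bibitem[DDSZ]{DDSZ} P. Daskalopoulos, W. Du, N. Sesum, Z. Zhao, \emph{Unique asymptotics of $SO(k)\times SO(n-k+1)$ symmetric ancient ovals of Ricci flow}, arXiv:2607.03383.

\bibitem[Den]{Den} Y. Deng, \emph{Classification of four-dimensional $\kappa$-noncollapsed steady gradient Ricci solitons with nonnegative sectional curvature}, arXiv:2611.39905.

\bibitem[DH]{DH} W. Du, R. Haslhofer, \emph{On uniqueness and nonuniqueness of ancient ovals}, arXiv:2105.13830.

\bibitem[Fan]{Fan} H. Fang, \emph{Symmetry and uniqueness of four-dimensional steady Ricci solitons}, arXiv:2612.01639.

\bibitem[Fat]{Fat} V. Fateev, \emph{The sigma model (dual) representation for a two-parameter family of integrable quantum field theories}, Nuclear Phys. B 473 (1996).

\bibitem[GK]{GK} K. Grove, H. Karcher, \emph{How to conjugate $C^1$-close group actions}, Math. Z. 132 (1973).

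\bibitem[Ham86]{Ham86} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).

\bibitem[Ham93]{Ham93} R. Hamilton, \emph{The Harnack estimate for the Ricci flow}, J. Differential Geom. 37 (1993).

\bibitem[Ham95]{Ham95} R. Hamilton, \emph{A compactness property for solutions of the Ricci flow}, Amer. J. Math. 117 (1995).

\bibitem[Has]{Has} R. Haslhofer, \emph{On $\kappa$-solutions and canonical neighborhoods in 4d Ricci flow}, arXiv preprint, August 2023.

\bibitem[HIMW]{HIMW} D. Hoffman, T. Ilmanen, F. Mart\'in, B. White, \emph{Graphical translators for mean curvature flow}, Calc. Var. Partial Differential Equations 58 (2019).

\bibitem[Kot]{Kot} B. Kotschwar, \emph{Time-analyticity of solutions to the Ricci flow}, Amer. J. Math. 137 (2015).

\bibitem[Lai]{Lai} Y. Lai, \emph{Ricci flow under local almost non-negative curvature conditions}, Adv. Math. 343 (2019), arXiv:1804.08073.

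\bibitem[LP]{LP} L. Lavoyer, L. Peachey, \emph{Steady gradient Ricci solitons with $O(p)\times O(q)$ symmetry}, arXiv:2509.25081.

\bibitem[LY]{LY} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

\bibitem[Per1]{Per1} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Per2]{Per2} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\end{thebibliography}

\end{document}
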